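\documentclass{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}

\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\ol}{\overline}
\newcommand{\ls}{\leqslant}
\newcommand{\gs}{\geqslant}
\newcommand{\dfn}[1]{\textsf{#1}}
\newcommand{\CMz}{\mathfrak{MCM}_0}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\edim}{edim}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tor}{Tor}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
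\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{Minimal Multiplicity and Countable Cohen-Macaulay Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(R,\m,k)$ be a Cohen-Macaulay local ring of dimension $d\gs 2$ that has finite Cohen-Macaulay type, or has countable Cohen-Macaulay type with $k$ uncountable. We prove that $(\ol{\q^d}:\m^{d-2})\subseteq\q$ for every parameter ideal $\q$. It follows that $R$ has minimal multiplicity, which settles a conjecture of Eisenbud and Herzog. We deduce the folklore conjecture that a Gorenstein local ring of countable type with uncountable residue field is a hypersurface. No grading, completeness, or restriction on the characteristic is needed. We also show that excellent $\mathbb{Q}$-algebras of finite Cohen-Macaulay type and dimension at least two have rational singularities.
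\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Throughout, $(R,\m,k)$ is a Cohen-Macaulay local ring of dimension $d$, unless it is declared to be graded. One says that $R$ has \dfn{finite} (respectively, \dfn{countable}) \dfn{Cohen-Macaulay type} if its indecomposable maximal Cohen-Macaulay modules fall into finitely many (respectively, at most countably many) isomorphism classes. For a standard graded ring, \dfn{graded finite} and \dfn{graded countable} type are defined by counting graded modules up to a shift in degree. The book \cite{LW} is a general reference.

For hypersurfaces these conditions are well understood. Over an uncountable algebraically closed field of characteristic zero, H.~Kn\"orrer \cite{Kn} and R.-O.~Buchweitz, G.-M.~Greuel and F.-O.~Schreyer \cite{BGS} proved that the singular complete hypersurfaces of finite type are the ADE singularities. In positive dimension, the only further ones of countable type are $k[[x,y,z_2,\dots,z_d]]/(f)$ with
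\begin{align*}
(A_\infty):&\quad f=y^2+z_2^2+\cdots+z_d^2,\\
(D_\infty):&\quad f=xy^2+z_2^2+\cdots+z_d^2.
\end{align*}
J.~Herzog \cite{He} showed that Gorenstein rings of finite type are hypersurfaces. The countable analogue is a folklore conjecture; see \cite[Conjecture 1.1]{St} and \cite[Section 3]{KLT}.

\begin{conj}\label{conj:gor}
If $R$ is Gorenstein of countable Cohen-Macaulay type and $k$ is uncountable, then $R$ is a hypersurface.
\end{conj}

The assumption on $k$ cannot be omitted, because a countable ring has only countably many finitely generated modules. The conjecture is known for complete intersections with algebraically closed residue field; see \cite[Section 3]{KLT}.

A second conjecture comes from the classification of standard graded rings of graded finite type by D.~Eisenbud and J.~Herzog \cite{EH}. It is \cite[Conjecture 7.21]{LW}, and it is still listed as open in \cite{KT}.

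\begin{conj}[Eisenbud--Herzog]\label{conj:EH}
If $R$ has finite Cohen-Macaulay type and $d\gs2$, then $R$ has minimal multiplicity.
\end{conj}

The closest earlier work on both questions concerns standard graded rings. B.~Stone \cite[Theorem 4.2]{St} proved that such a ring of graded countable type and positive dimension, over an uncountable field, is \dfn{super-stretched}. This means that every homogeneous system of parameters $x_1,\dots,x_d$ satisfies
\begin{equation}\label{eq:SS}
\dim_k\big(R/(x_1,\dots,x_d)\big)_i\ls 1\quad\text{for all } i\gs \textstyle\sum_j\deg x_j-d+2.
\end{equation}
He deduced the graded form of Conjecture \ref{conj:gor} in dimension one, and minimal multiplicity for non-Gorenstein graded rings of dimension at least three; see also \cite{St2}. Later, D.~Faenzi and J.~Pons-Llopis \cite{FP} determined the graded representation type of all reduced standard graded Cohen-Macaulay rings of dimension at least two over an algebraically closed field of characteristic different from two. All of these arguments depend on the grading.

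In this paper we remove the grading and prove both conjectures. Our main result is the following; a more precise form is Theorem \ref{thm:main}.

\begin{thm}\label{thm:intro}
Let $d\gs2$. Assume that $R$ has finite Cohen-Macaulay type, or that $R$ has countable Cohen-Macaulay type and $k$ is uncountable. Then
\begin{equation}\label{eq:BS}
\big(\,\ol{\q^{\,d}}:\m^{d-2}\big)\subseteq\q\quad\text{for every parameter ideal }\q.
\end{equation}
In particular, $R$ has minimal multiplicity.
\end{thm}

Here the bar denotes integral closure. The inclusion \eqref{eq:BS} is a local version of \eqref{eq:SS} with the bound $1$ replaced by $0$, and its exponent $d-2$ is optimal (Remark \ref{rem:sharp}). Conjecture \ref{conj:gor} is deduced in Theorem \ref{thm:gor}. Combined with \cite{BGS}, it answers in the Gorenstein case the question of C.~Huneke and G.~Leuschke \cite{HL03} whether an isolated singularity of countable type has finite type (Corollary \ref{cor:class}). The inclusion \eqref{eq:BS} also yields rational singularities (Corollary \ref{cor:rational}). We do not classify the non-Gorenstein rings of finite or countable type.

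The proof uses a family of curves $\lambda$ in $\Spec R$. Each curve carries a finite birational algebra $U_\lambda$, whose $(d-1)$st syzygy $M_\lambda$ is maximal Cohen-Macaulay. Any fixed module has a certain lifting property along all sufficiently general curves. If \eqref{eq:BS} fails, then for general $\lambda$ the module $M_\lambda$ does not have this property along its own curve, so a small set of modules cannot account for all the $M_\lambda$. Two ideas are borrowed. Following the top Koszul class inside a syzygy goes back to \cite{EH} and \cite{St}, and syzygies of Ulrich modules on linear sections are the main tool of \cite{FP}. The lifting property takes the place of the degree comparisons in those papers.

\subsection{Preliminaries}

We write $\ell$ for length, $e(R)$ for the multiplicity, and $\edim R$ for the embedding dimension. The ring $R$ has \dfn{minimal multiplicity} if $e(R)=\edim R-d+1$, and it is a \dfn{hypersurface} if $\edim R\ls d+1$. A \dfn{parameter ideal} is an ideal generated by a full system of parameters. When $k$ is infinite, a minimal reduction $\q$ of $\m$ is a parameter ideal generated by part of a minimal generating set of $\m$, and $e(R)=\ell(R/\q)$. In that case $R$ has minimal multiplicity if and only if $\m^2\subseteq\q$.

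Let $\CMz(R)$ be the category of maximal Cohen-Macaulay $R$-modules that are free on the punctured spectrum. For a set $\cX$ of modules, $\add\cX$ consists of the direct summands of finite direct sums of members of $\cX$. For a sequence $\mathbf c=c_1,\dots,c_n$, we write $H_i(\mathbf c;L)$ for Koszul homology. Recall that Koszul cohomology satisfies $H^i(\mathbf c;L)\simeq H_{n-i}(\mathbf c;L)$.

We will need the following standard fact.

\begin{lem}\label{lem:avoid}
Let $k$ be infinite. Given fewer than $|k|$ non-zero polynomials in $k[Z_1,\dots,Z_n]$, there is a point of $k^n$ at which none of them vanishes.
\end{lem}
\begin{proof}
View each polynomial as a polynomial in $Z_n$ and select one of its non-zero coefficients. By induction, there is a point of $k^{n-1}$ at which no selected coefficient vanishes. The resulting polynomials in $Z_n$ have fewer than $|k|$ roots altogether.
\end{proof}

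\section{Curve Sections and Their Syzygies}\label{sec:curves}

In this section $d\gs2$ and $n=d-1$. We fix a parameter ideal $\q=(t,x_1,\dots,x_n)$ and an element $a\in R$ such that
\[
a\,\m^{n-1}\subseteq\ol{\q^{\,d}}.
\]
The goal is Proposition \ref{prop:key}, a criterion for $a$ to lie in $\q$.

\subsection{A Family of Modules}

Set
\[
S=R[Z_1,\dots,Z_n]/(x_1-tZ_1,\dots,x_n-tZ_n).
\]
The sequence $t,x_1-tZ_1,\dots,x_n-tZ_n$ is regular on $R[Z_1,\dots,Z_n]$, and it may be permuted after localizing at any prime that contains it. Hence $t$ is a non-zerodivisor on $S$, and $S\subseteq S[1/t]=R[1/t]$. Note that
\[
\q S=tS\qquad\text{and}\qquad S/\m S=k[Z_1,\dots,Z_n].
\]

Every $b\in a\m^{n-1}$ is integral over the ideal $\q^dS=t^dS$, so $b/t^d$ is integral over $S$. Therefore
\[
T=S\big[\,b/t^d \mid b\in a\m^{n-1}\big]\subseteq R[1/t]
\]
is a finite $S$-algebra. Fix $N\gs1$ with $t^NT\subseteq S$, and define two ideals of $S$:
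\[
J=t^NT=(g_1,\dots,g_r),\qquad \fc=(t^NS:_SJ)=\{s\in S\mid sT\subseteq S\}.
\]
Both contain $t^N$.

Choose once and for all a representative $\tilde\mu\in R$ of each $\mu\in k$. For $\lambda\in k^n$ put
\[
c_i=Z_i-\tilde\lambda_i\in S,\qquad y_i=x_i-\tilde\lambda_it\in R,\qquad B=R/(\mathbf y)=S/(\mathbf c).
\]
We suppress the dependence on $\lambda$ from this notation. In $S$ we have $y_i=tc_i$. Since $(t,\mathbf y)=\q$, the sequence $\mathbf y$ is regular, $B$ is a one-dimensional Cohen-Macaulay ring, $t$ is a non-zerodivisor on $B$, and $B/tB=R/\q$.

The surjection $\pi\colon S\to B$ extends to $\pi\colon R[1/t]\to B[1/t]$. Let $U=U_\lambda=\pi(T)$. This is a finite $B$-algebra with $B\subseteq U\subseteq B[1/t]$, and by construction
\begin{equation}\label{eq:U}
\pi(J)=t^NU,\qquad \pi(\fc)U\subseteq B,\qquad a\m^{n-1}U\subseteq t^dU.
\end{equation}
Finally, let $M_\lambda$ be the $n$th syzygy of $U_\lambda$ in a minimal free resolution over $R$.

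\begin{lem}\label{lem:family}
Each $M_\lambda$ belongs to $\CMz(R)$. Its number of generators is bounded independently of $\lambda$.
\end{lem}
\begin{proof}
As $t$ is regular on $U$, the depth lemma shows that $M_\lambda$ has depth $d$. Let $\p\ne\m$ be a prime. If $\p\not\supseteq(\mathbf y)$, then $U_\p=0$. Otherwise $t\notin\p$, and $U_\p=B_\p$. In both cases $U_\p$ has finite projective dimension, so the maximal Cohen-Macaulay $R_\p$-module $(M_\lambda)_\p$ is free.

Since $U/B$ has finite length, $\ell(U/tU)=\ell(B/tB)=\ell(R/\q)$. The number of generators of $M_\lambda$ is the Betti number
\[
\beta_n^R(U)=\beta_n^{R/tR}(U/tU)\ls\ell(R/\q)\,\beta_n^{R/tR}(k).\qedhere
\]
\end{proof}

\begin{example}
Let $R=\mathbb C[[t,x,z]]/(z^3-t^3-x^3)$, $\q=(t,x)$ and $a=z^2$. If $\lambda^3\ne-1$, the curve $x=\lambda t$ is a union of three lines, and $U_\lambda=B[z^2/t^2]$ is its normalization. Thus $M_\lambda$ is the direct sum of the prime ideals of these lines. Here the family recovers the rank one modules given by points of the elliptic curve.
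\end{example}

\subsection{General Curves}

\begin{defn}
A point $\lambda\in k^n$ is \dfn{general for} an $S$-module $L$ if $H_i(\mathbf c;L)=0$ for all $i>0$.
\end{defn}

\begin{lem}\label{lem:generic}
Let $L$ be a finitely generated $S$-module annihilated by a power of $t$. There is a non-zero $f\in k[Z_1,\dots,Z_n]$ such that every $\lambda$ with $f(\lambda)\ne0$ is general for $L$.
\end{lem}
\begin{proof}
Since $\q S=tS$, a power of $\m$ annihilates $L$. Thus $L$ has a finite filtration whose factors $P_j=\m^jL/\m^{j+1}L$ are finitely generated over $k[Z_1,\dots,Z_n]$. Choose $f\neq0$ such that every $(P_j)_f$ is free over $k[Z_1,\dots,Z_n]_f$.

The element $c_i$ acts on $P_j$ as $Z_i-\lambda_i$, so $f$ acts on $H_i(\mathbf c;P_j)$ as the scalar $f(\lambda)$. If this scalar is non-zero, then $H_i(\mathbf c;P_j)=H_i(\mathbf c;(P_j)_f)=0$ for $i>0$. The long exact sequences of Koszul homology finish the proof.
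\end{proof}

For a finitely generated $R$-module $M$, write $M_S=M\otimes_RS$, so that $M_S/\mathbf cM_S=M/\mathbf yM$. Define
\[
\Phi_M\colon M_S\longrightarrow (M_S/t^NM_S)^r,\qquad v\longmapsto(g_1v,\dots,g_rv),
\]
and put $C(M)=\coker\Phi_M$. Then $C$ is an additive functor that does not depend on $\lambda$. Its values are finitely generated $S$-modules annihilated by $t^N$. The next lemma is the lifting property mentioned in the introduction.

\begin{lem}\label{lem:lift}
Suppose that $\lambda$ is general for $C(M)$. If $w\in M/\mathbf yM$ satisfies $\pi(J)w\subseteq t^N(M/\mathbf yM)$, then $w$ is the image of an element $v\in M_S$ with $Jv\subseteq t^NM_S$.
\end{lem}
\begin{proof}
Let $P$ be the target of $\Phi_M$ and $I$ its image. Because $H_1(\mathbf c;P/I)=0$, the map $I/\mathbf cI\to P/\mathbf cP$ is injective. Take any preimage $v_0\in M_S$ of $w$. The hypothesis on $w$ says that $\Phi_M(v_0)\in\mathbf cP$. Hence $\Phi_M(v_0)=\sum_j c_j\Phi_M(v_j)$ for some $v_j\in M_S$, and $v=v_0-\sum_j c_jv_j$ is as required.
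\end{proof}

We now test the module $M_\lambda$ against its own curve.

\begin{prop}\label{prop:key}
Suppose that some $\lambda\in k^n$ is general for $C(M_\lambda)$ and for each of the modules $S/\m^j\fc$ with $0\ls j\ls n-1$. Then $a\in\q$.
\end{prop}
\begin{proof}
Write $M=M_\lambda$ and truncate a minimal free resolution of $U$ to get an exact sequence
\[
0\longrightarrow G_n=M\xrightarrow{\ \partial\ }G_{n-1}\xrightarrow{\ \partial\ }\cdots\xrightarrow{\ \partial\ }G_0\xrightarrow{\ \varepsilon\ }U\longrightarrow0.
\]
Here $G_0,\dots,G_{n-1}$ are free and $\partial G_i\subseteq\m G_{i-1}$. The Koszul complex $K(\mathbf y;R)$ resolves $B$, so the inclusion $B\subseteq U$ lifts to a chain map $\alpha\colon K(\mathbf y;R)\to G$ with $\varepsilon\alpha_0(1)=1$. Denote the standard basis of a Koszul complex on $n$ elements by $e_I$, for $I\subseteq\{1,\dots,n\}$, and the top basis element by $e_{\mathrm{top}}$. Set $u=\alpha_n(e_{\mathrm{top}})\in M$.

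\smallskip
\emph{Step 1: lifting the top Koszul class.}
Since $\partial u\in\mathbf yG_{n-1}$, the class $\bar u\in M/\mathbf yM$ lies in the submodule
\[
W=\ker(M/\mathbf yM\to G_{n-1}/\mathbf yG_{n-1})=H_n(G\otimes_RB).
\]
Each $G_i$ is maximal Cohen-Macaulay, so $\Tor^R_j(G_i,B)=0$ for $j>0$. This gives isomorphisms of $B$-modules
\[
W\simeq\Tor_n^R(U,B)\simeq H_n(\mathbf y;U)=U.
\]
By \eqref{eq:U} we have $\pi(J)U=t^NU$, and hence $\pi(J)W=t^NW$. Thus Lemma \ref{lem:lift} applies to $\bar u$. We obtain $v_1,\dots,v_n\in M_S$ such that
\[
v=u\otimes1-\textstyle\sum_j c_jv_j\qquad\text{satisfies}\qquad Jv\subseteq t^NM_S.
\]
Let $G'=G\otimes_RS$. Then $J\,\partial v\subseteq t^NG'_{n-1}$. As $G'_{n-1}$ is free over $S$, this means that
\begin{equation}\label{eq:dv}
\partial v\in\fc\,G'_{n-1}.
\end{equation}

\smallskip
\emph{Step 2: rescaling.}
Let $K=K(\mathbf c;S)$, with differential $\delta$. Because $y_j=tc_j$, the formula
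\[
\gamma_i(e_I)=t^{\,n-i}\alpha_i(e_I)\otimes1,\qquad |I|=i,
\]
defines a chain map $\gamma\colon K\to G'$. Define $\varepsilon'\colon G'_0\to U$ by $\varepsilon'(g\otimes s)=\pi(s)\varepsilon(g)$. Then
\begin{equation}\label{eq:tn}
\varepsilon'\gamma_0(1)=t^n.
\end{equation}
Since $\varepsilon'\partial=0$, equation \eqref{eq:tn} remains true when $\gamma$ is replaced by a homotopic map.

Given an $S$-linear map $h\colon K_{i-1}\to G'_i$, \emph{modifying $\gamma$ by $h$} will mean replacing $\gamma_i$ by $\gamma_i-h\delta$ and $\gamma_{i-1}$ by $\gamma_{i-1}-\partial h$. This does not change the homotopy class of $\gamma$.

The coordinates of $\delta e_{\mathrm{top}}$ are the elements $\pm c_j$. So there is a map $h\colon K_{n-1}\to G'_n=M_S$ with $h\delta(e_{\mathrm{top}})=\sum_j c_jv_j$. After modifying $\gamma$ by $h$ we have $\gamma_n(e_{\mathrm{top}})=v$. By \eqref{eq:dv}, the map $\partial\gamma_n$ now takes values in $\fc\,G'_{n-1}$.

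\smallskip
\emph{Step 3: descending the resolution.}
Put $\fa_i=\m^{n-1-i}\fc$ for $0\ls i\ls n-1$. Suppose that $\partial\gamma_{i+1}$ takes values in $\fa_iG'_i$; we have just arranged this for $i=n-1$. As $\gamma_i\delta=\partial\gamma_{i+1}$, the reduction of $\gamma_i$ modulo $\fa_i$ is a cocycle of degree $i$ in $\Hom_S(K,G'_i/\fa_iG'_i)$. Now $G'_i$ is free, and by hypothesis
\[
H^i(\mathbf c;S/\fa_i)\simeq H_{n-i}(\mathbf c;S/\fa_i)=0.
\]
Hence $\gamma_i\equiv h\delta$ modulo $\fa_iG'_i$ for some $h\colon K_{i-1}\to G'_i$, where $h=0$ if $i=0$. After modifying $\gamma$ by $h$, the map $\gamma_i$ takes values in $\fa_iG'_i$. If $i>0$, minimality of the resolution then shows that $\partial\gamma_i$ takes values in $\m\fa_iG'_{i-1}=\fa_{i-1}G'_{i-1}$, and we may repeat the argument with $i-1$.

At the end we have $\gamma_0(1)\in\m^{n-1}\fc\,G'_0$. By \eqref{eq:tn},
\[
t^n\in\m^{n-1}\pi(\fc)U.
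\]
Multiplying by $a$ and using \eqref{eq:U}, we find that $at^n\in t^d\pi(\fc)U\subseteq t^dB$. Since $d=n+1$ and $t$ is a non-zerodivisor on $B$, the image of $a$ lies in $tB$. That is, $a\in(t,\mathbf y)=\q$.
\end{proof}

\section{Parameter Ideals and Countable Type}\label{sec:main}

We first combine Proposition \ref{prop:key} with a counting argument.

\begin{prop}\label{prop:count}
Keep the notation of Section \ref{sec:curves} and assume that $k$ is infinite. Let $\cX$ be a set of finitely generated $R$-modules with $|\cX|<|k|$. If $M_\lambda\in\add\cX$ for every $\lambda\in k^n$, then $a\in\q$.
\end{prop}
\begin{proof}
Apply Lemma \ref{lem:generic} to the modules $C(X)$ for $X\in\cX$, and to the modules $S/\m^j\fc$ for $0\ls j\ls n-1$. By Lemma \ref{lem:avoid}, some $\lambda$ is general for all of them. Since $C$ is additive and $M_\lambda\in\add\cX$, this $\lambda$ is also general for $C(M_\lambda)$. Now use Proposition \ref{prop:key}.
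\end{proof}

Finite residue fields are handled by the usual ascent along \'etale extensions, as in R.~Wiegand's work \cite{Wi}.

\begin{lem}\label{lem:ascent}
Assume that $k$ is finite and that $\CMz(R)$ contains only finitely many indecomposable modules $X_1,\dots,X_s$ up to isomorphism. Then there is a flat local extension $R\to R'$ such that $R'$ is Cohen-Macaulay with maximal ideal $\m R'$, the field $R'/\m R'$ is infinite, and
\[
\CMz(R')\subseteq\add\{R'\otimes_RX_1,\dots,R'\otimes_RX_s\}.
\]
\end{lem}
\begin{proof}
Let $R_0=R$ and $R_{i+1}=R_i[Y]/(f_i)$, where $f_i$ is a monic lift of an irreducible quadratic polynomial over the residue field of $R_i$. Each $R_i$ is local with maximal ideal $\m R_i$ and is finite \'etale over $R$. The union $R'$ is a Noetherian local ring with maximal ideal $\m R'$, flat over each $R_i$ \cite[$0_{\mathrm{III}}$, 10.3.1.3]{EGA}. It is therefore Cohen-Macaulay, and its residue field is infinite.

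A module in $\CMz(R')$ is finitely presented, so it has the form $R'\otimes_{R_i}L$ for some $i$ and some finitely generated $R_i$-module $L$. By faithful flatness $L\in\CMz(R_i)$. As $R_i$ is finite and free over $R$, we also have $L\in\CMz(R)$, so $L$ is a direct sum of copies of the $X_j$ as an $R$-module. The multiplication map $R_i\otimes_RR_i\to R_i$ splits as a map of bimodules. Hence $L$ is a direct summand of the $R_i$-module $R_i\otimes_RL$. Tensoring with $R'$ gives the result.
\end{proof}

We can now prove the main theorem. It contains Theorem \ref{thm:intro}, and hence Conjecture \ref{conj:EH}.

\begin{thm}\label{thm:main}
Let $(R,\m,k)$ be a Cohen-Macaulay local ring of dimension $d\gs2$. Assume that one of the following holds.
\begin{enumerate}
\item The category $\CMz(R)$ has only finitely many indecomposable modules up to isomorphism.
\item The field $k$ is infinite and, for each integer $b$, the indecomposable modules in $\CMz(R)$ with at most $b$ generators form fewer than $|k|$ isomorphism classes.
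\end{enumerate}
Then $(\ol{\q^d}:\m^{d-2})\subseteq\q$ for every parameter ideal $\q$, and $R$ has minimal multiplicity.
\end{thm}
\begin{proof}
Suppose first that $k$ is infinite, so that (2) holds. Fix $\q$ and $a\in(\ol{\q^d}:\m^{d-2})$, and form the modules $M_\lambda$. By Lemma \ref{lem:family} they lie in $\CMz(R)$ and need at most $b$ generators, for some $b$ independent of $\lambda$. Let $\cX$ be a set of representatives of the indecomposable modules in $\CMz(R)$ with at most $b$ generators. Each $M_\lambda$ is a direct sum of members of $\cX$, so $a\in\q$ by Proposition \ref{prop:count}.

If $\q$ is a minimal reduction of $\m$, then $\m^2\cdot\m^{d-2}=\m^d\subseteq\ol{\q^d}$. Thus $\m^2\subseteq\q$, and $R$ has minimal multiplicity.

Now let $k$ be finite, and take $R'$ as in Lemma \ref{lem:ascent}. The same argument applies to $R'$, with the finite set $\cX=\{R'\otimes_RX_j\}$. So both conclusions hold for $R'$. They descend to $R$, because $\q R'\cap R=\q$ and the two rings have the same dimension, embedding dimension and multiplicity.
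\end{proof}

\begin{rem}\label{rem:sharp}
The exponent $d-2$ cannot be increased for any singular ring with infinite residue field. Indeed, a minimal reduction $\q$ of $\m$ satisfies $\m\subseteq(\ol{\q^d}:\m^{d-1})$, and $\m\subseteq\q$ only when $R$ is regular. The assumption $d\gs2$ is also needed: the $D_4$ curve $\mathbb C[[x,y]]/(xy(x+y))$ has finite type but does not have minimal multiplicity.
\end{rem}

\subsection{Graded Countable Type}

The same modules improve the bound \eqref{eq:SS} for graded rings. For reduced rings over an algebraically closed field of characteristic different from two, the following can also be read off from the classification in \cite{FP}.

\begin{cor}\label{cor:graded}
Let $(R,\m,k)$ be a standard graded Cohen-Macaulay ring of dimension $d\gs2$ over an uncountable field. If $R$ has graded countable Cohen-Macaulay type, then $R$ has minimal multiplicity, and every homogeneous system of parameters $x_1,\dots,x_d$ satisfies
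\[
\big(R/(x_1,\dots,x_d)\big)_i=0\quad\text{for all } i\gs\textstyle\sum_j\deg x_j-d+2.
\]
\end{cor}
\begin{proof}
Let $\q$ be generated by a linear system of parameters, and let $a\in R_2$. Then $a\m^{d-2}\subseteq\ol{\q^d}$. Carry out the construction of Section \ref{sec:curves} over $R_\m$, using the representatives $\tilde\mu=\mu\in k$.

The $y_i$ are linear forms, and $U_\lambda$ is generated as a $B$-algebra by finitely many fractions $b/t^d$ with $b\in R_d$. Thus $U_\lambda$ is the localization of a finitely generated graded $R$-module, and $M_\lambda$ is the localization of a graded maximal Cohen-Macaulay module. Let $\cX$ consist of the localizations of the indecomposable graded maximal Cohen-Macaulay modules, taken up to isomorphism and shift. This set is countable, so Proposition \ref{prop:count} gives $a\in\q R_\m\cap R=\q$.

Hence $R$ has minimal multiplicity, and its Hilbert series is $(1+hz)/(1-z)^d$ for some $h\gs0$. The Hilbert series of $R/(x_1,\dots,x_d)$ is then
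\[
(1+hz)\prod_j\big(1+z+\cdots+z^{\deg x_j-1}\big),
\]
a polynomial of degree at most $\sum_j\deg x_j-d+1$.
\end{proof}

\subsection{Rational Singularities}

Theorem \ref{thm:main} implies that $\ol{\q^d}\subseteq\q$ for all parameter ideals. The link between this Brian\c{c}on--Skoda property and rational singularities is due to J.~Lipman and B.~Teissier \cite{LT}. For rings of finite type over an algebraically closed field of characteristic zero, rationality was known in the graded case \cite{EH}. It was also known for complete rings of dimension two, which are quotient singularities \cite{Au,Es}.

We use two facts about an excellent normal local $\mathbb Q$-algebra $R$ of dimension $d$ whose singular locus is $\{\m\}$. First, the blow-up $Y$ of some $\m$-primary ideal is regular \cite[Theorem 1.1]{Te}. Second, if $E\subseteq Y$ is the closed fiber, then $H^i_E(Y,\cO_Y)=0$ for $i<d$. This is the dual form of Grauert--Riemenschneider vanishing; see \cite{Mu} for this generality.

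\begin{cor}\label{cor:rational}
Let $R$ be an excellent Cohen-Macaulay local ring of dimension $d\gs2$ that contains $\mathbb Q$. Assume that $R$ has finite Cohen-Macaulay type, or that $R$ is an isolated singularity of countable Cohen-Macaulay type with $k$ uncountable. Then $R$ has rational singularities.
\end{cor}
\begin{proof}
Rings of finite type are isolated singularities \cite[Corollary 2]{HL02}, so in both cases $R$ is normal by Serre's criterion. We may assume that $R$ is singular. Let $Y$ be a regular blow-up of an $\m$-primary ideal $I$. We must show that $H^i(Y,\cO_Y)=0$ for $i>0$.

Choose a minimal reduction $(x_1,\dots,x_d)$ of $I$. Then $Y$ is covered by the $d$ affine charts $\Spec R[I/x_j]$, so $H^i(Y,\cO_Y)=0$ for $i\gs d$. For $1\ls i\ls d-1$, the vanishing of $H^i_E(Y,\cO_Y)$ gives an injection
\[
H^i(Y,\cO_Y)\hookrightarrow H^i(Y\setminus E,\cO_Y)=H^{i+1}_\m(R).
\]
The target is zero when $i<d-1$.

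A class in $H^{d-1}(Y,\cO_Y)$ is represented by a \v{C}ech cocycle $a/(x_1\cdots x_d)^s$ with $s\gs1$ and $a\in I^{ds}$. The parameter ideal $\q=(x_1^s,\dots,x_d^s)$ is a reduction of $I^s$, so $a\in\ol{\q^d}$. By Theorem \ref{thm:main} we have $a\in\q$. Thus the class maps to zero in $H^d_\m(R)$, and so it is zero.
\end{proof}

\section{Gorenstein Rings of Countable Type}\label{sec:gor}

To prove Conjecture \ref{conj:gor}, it remains to treat rings of dimension at most one.

\subsection{Rings of Dimension at Most One}

The following bounds are of a classical kind; compare \cite[Chapters 3 and 4]{LW} and, for graded rings, \cite{St2}. We include a proof because we need them without any reducedness assumption.

\begin{prop}\label{prop:low}
Assume that $R$ has countable Cohen-Macaulay type and that $k$ is uncountable. If $d=0$, then $\edim R\ls1$. If $d=1$, then $e(R)\ls3$.
\end{prop}
\begin{proof}
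Let $d=0$. If $\edim R\gs2$, there are uncountably many ideals between $\m^2$ and $\m$. The corresponding cyclic modules are indecomposable and have distinct annihilators, a contradiction.

Let $d=1$, let $(t)$ be a minimal reduction of $\m$, and put $U=R[\m/t]\subseteq R[1/t]$. This is a finite $R$-algebra with $\m U=tU$, so $D=U/tU$ is a $k$-algebra of dimension $e(R)$. For $\xi\in D$, let $L_\xi\subseteq U$ be the preimage of $k+k\xi$. It is a maximal Cohen-Macaulay module containing $R$, and $UL_\xi=U$.

An isomorphism $L_\xi\to L_\eta$ is multiplication by a unit $u$ of $R[1/t]$. From $uL_\xi=L_\eta$ we get $uU=U$, so $u$ is a unit of $U$. Since $1\in L_\eta$, we have $u^{-1}\in L_\xi$. It follows that
\[
\eta=(p_0+p_1\xi)^{-1}(p_2+p_3\xi)
\]
for some $p_i\in k$ such that $p_0+p_1\xi$ is a unit of $D$. For fixed $\xi$, all such $\eta$ lie in the image of a rational map from $\mathbb P^3_k$ to the affine space $D$. If $e(R)\gs4$, they therefore lie in the zero set of a non-zero polynomial. There are only countably many maximal Cohen-Macaulay modules up to isomorphism, so countably many such zero sets cover $D$. This contradicts Lemma \ref{lem:avoid}.
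\end{proof}

We obtain the sharp local form of Stone's restriction on $h$-vectors \cite[Corollary 4.5]{St}.

\begin{cor}\label{cor:hvector}
Assume that $R$ has countable Cohen-Macaulay type, $k$ is uncountable, and $d\gs1$. Let $\q$ be a minimal reduction of $\m$. The Hilbert function of $R/\q$ is
\begin{enumerate}
\item $(1)$, $(1,1)$, $(1,2)$ or $(1,1,1)$ if $d=1$;
\item $(1)$ or $(1,h)$ for some $h\gs1$ if $d\gs2$.
\end{enumerate}
\end{cor}
\begin{proof}
If $d=1$, then $\ell(R/\q)\ls3$ by Proposition \ref{prop:low}. If $d\gs2$, then $\m^2\subseteq\q$ by Theorem \ref{thm:main}.
\end{proof}

Every Hilbert function on this list occurs for a ring of finite type. In dimension one, take a line, two lines, the three coordinate axes in three-space, and the $D_4$ curve. In dimension two, take the Veronese subrings of $\mathbb C[[u,v]]$; see \cite{EH}.

\subsection{Arbitrary Dimension}

\begin{thm}\label{thm:gor}
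Let $(R,\m,k)$ be a Gorenstein local ring with uncountable residue field. If $R$ has countable Cohen-Macaulay type, then $R$ is a hypersurface. If moreover $d\gs2$, then $e(R)\ls2$.
\end{thm}
\begin{proof}
The case $d=0$ is part of Proposition \ref{prop:low}. For $d\gs1$, let $\q$ be a minimal reduction of $\m$. The socle of the Gorenstein ring $R/\q$ is one-dimensional, so a Hilbert function $(1,h)$ forces $h=1$. By Corollary \ref{cor:hvector}, the Hilbert function of $R/\q$ is $(1)$, $(1,1)$ or $(1,1,1)$, and the last occurs only when $d=1$. In each case $\edim R=\edim(R/\q)+d\ls d+1$, and $e(R)=\ell(R/\q)\ls2$ when $d\gs2$.
\end{proof}

\begin{cor}\label{cor:class}
Let $R$ be a complete Gorenstein local ring of positive dimension with an uncountable algebraically closed coefficient field of characteristic zero. Then $R$ has countable Cohen-Macaulay type if and only if it is regular, an ADE singularity, or one of the hypersurfaces $(A_\infty)$ and $(D_\infty)$. In particular, if $R$ is an isolated singularity of countable type, then it has finite type.
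\end{cor}
\begin{proof}
By Theorem \ref{thm:gor}, countable type forces $R$ to be a hypersurface. The classification of \cite{Kn,BGS} recalled in the introduction now applies; see also \cite[Theorem 14.16]{LW}. The singularities $(A_\infty)$ and $(D_\infty)$ are not isolated.
\end{proof}

\end{document}
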